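\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rc}{\mathcal{R}c}
\newcommand{\Sc}{\mathcal{R}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\sca}{\mathfrak{s}}
\newcommand{\xx}{\mathfrak{x}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\TB}{\mathrm{TB}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Collapsing of non-compact 4-d Ricci shrinkers]{Collapsing of Non-compact $4$-Dimensional Shrinking Ricci Solitons with Bounded Euler Characteristic}
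\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ricci soliton, entropy, collapsing, gluing, Taub-bolt metric}

\begin{document}
\begin{abstract}
Bing Wang conjectured that, apart from quotients of the round cylinder, the entropy of a complete non-compact four dimensional shrinking Ricci soliton is bounded below in terms of its Euler characteristic. We disprove this conjecture. For every large $n$ we construct an asymptotically conical gradient shrinker with Euler characteristic $2$, fundamental group $\Z_n$ and entropy $-2\log n+o(1)$. These solitons have uniformly bounded scalar curvature and collapse to a flat quadrant. In the appendix, we determine the circle invariant decaying deformations of the Taub-bolt metric.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
By a 4-d Ricci shrinker we mean a complete Riemannian manifold $(M^4,g)$ together with a function $f$ such that
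\begin{equation}\label{eq:shrinker}
\Rc_g+\nabla^2f=\tfrac12g,\qquad \Sc_g+|\nabla f|^2=f.
\end{equation}
The second identity only fixes the additive constant in $f$. With this choice, Perelman's entropy of the soliton is
$$\mathcal W(M,g,f)=\log\Big((4\pi)^{-2}\int_Me^{-f}\,dV_g\Big).$$

A lower bound on $\mathcal W$ is a non-collapsing condition. It is the standing hypothesis in the compactness theorems of Haslhofer-M\"uller~\cite{HM} and Li-Li-Wang~\cite{LLW}. Huang~\cite{Huang} and Ge-Jiang~\cite{GJ} proved $\varepsilon$-regularity theorems that do without it, extending the work of Cheeger-Tian~\cite{CT} on Einstein manifolds. The declared a priori aim of~\cite{Huang} is to understand collapsing well enough to exclude it, and so to prove the following statement, recorded there as Conjecture~6.1.

\begin{conjecture}[Bing Wang]\label{conj}
For each $\bar E>0$ there is $\bar\omega>0$ such that every non-compact 4-d Ricci shrinker with $|\chi(M)|\le\bar E$ either is a cylinder $\R\times\mathbb S^3/\Gamma$ or satisfies $\mathcal W\ge-\bar\omega$.
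\end{conjecture}

Entropy bounds have since been obtained by Dong-Li~\cite{DL} under curvature and homotopy assumptions, and by J.~Zhang~\cite{Zh} for K\"ahler shrinkers. The closest result in the opposite direction is due to Ozuch~\cite{Oz}, who found closed positive Einstein four-manifolds with fixed Euler characteristic and arbitrarily large cyclic fundamental group. Those examples are compact and have constant potential, so they leave Conjecture~\ref{conj} open. Our main theorem settles it in the negative.

\begin{theorem}[Collapsing with bounded Euler characteristic]\label{thm:main}
For every sufficiently large integer $n$ there is an orientable, non-compact 4-d Ricci shrinker $(M_n,g_n,f_n)$ with a single, asymptotically conical end, such that
$$\chi(M_n)=2,\qquad \pi_1(M_n)=\Z_n,\qquad \mathcal W(M_n,g_n,f_n)=-2\log n+o(1).$$
In particular, Conjecture~\ref{conj} is false.
\end{theorem}

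The proof is a gluing construction, which we now outline.

\subsubsection*{\textbf{Starting point}} The flat cone $\R^4/\Gamma$ is a singular shrinker with entropy $-\log|\Gamma|$. For a suitable cyclic group of order $n^2$, its vertex can be smoothed with bounded topology: take the Gibbons-Hawking metric~\cite{GH} with $n$ centers equally spaced on a circle, and divide by a free action of $\Z_n$, see~\cite{Su}. This does not lead to a soliton. A Ricci-flat region is static under the flow, while a shrinker has to contract. The failure is measured by the deformation $\oo$ which changes the radius of the circle. Obstructions of this type were found by Biquard~\cite{Bi}; see also Deruelle-Ozuch~\cite{DO}.

\subsubsection*{\textbf{A ring of bolts}} We replace every center by a copy of Page's Taub-bolt metric~\cite{Pa}. Unlike the original centers, the bolts attract one another, and each replacement is a change of order one. However, a whole ring of them is a \emph{small} perturbation when seen from unit distance. Its only effect to leading order is a cone angle $2\pi(1-\tau)$ along the ring, where
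$$\tau=\frac{(\log2)^2}{4\log n}.$$
Such a cone behaves like a string under tension and pulls the ring inwards. This allows the ring to contract self-similarly, at a rate comparable to $\tau$. Near the ring the metric is modeled on an explicit periodic solution. It is the Ehlers transform~\cite{Ge} of the Myers-Korotkin-Nicolai metric~\cite{My,KN,KRWY}, which also appears as a blow-up limit in~\cite{Oz}. It plays the role that the Ooguri-Vafa metric plays in~\cite{GW}.

\subsubsection*{\textbf{Key estimate}} The error of our approximate solution is only of size $1/\log n$, so we cannot afford to lose logarithms in the linear theory. We use the fact that any vector field is acceptable in the soliton equation. This makes the linearized equation underdetermined, and we may solve it in a different gauge at each scale. Proposition~\ref{prop:key} provides a uniformly bounded right inverse, modulo two explicit tensors.

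\subsubsection*{\textbf{Balancing}} The coefficients of these two tensors are removed by varying two parameters. One parameter is the soliton constant. The corresponding equation is the balance between the tension and the obstruction $\oo$, which we evaluate by the Bianchi identity (Proposition~\ref{prop:balance}).

\medskip
Theorem~1.2 of~\cite{Huang} describes the limits of non-compact 4-d Ricci shrinkers with bounded Euler characteristic and bounded scalar curvature, and allows them to have lower dimension. Our second theorem shows that this happens for solitons that are not cylinders. So a scalar curvature bound does not repair the conjecture.

\begin{theorem}\label{thm:limit}
The solitons of Theorem~\ref{thm:main} satisfy $\sup_{M_n}\Sc_{g_n}\to0$. Based at minimum points of $f_n$, they converge in the pointed Gromov-Hausdorff sense to the flat quadrant $\R^4/T^2$, based at its vertex.
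\end{theorem}

Section~2 describes the model geometries, and Section~3 assembles them into approximate solitons. The linear theory is in Section~4, and both theorems are proved in Section~5. Section~6 discusses what remains open. The appendix contains the nondegeneracy of the Taub-bolt metric.

\subsubsection*{\textbf{Notations}}
\begin{enumerate}
\item We put $L=\log n$ and $\ell=2\pi/n$, and $\tau$ is as above. Constants $C$ and the symbols $O(\cdot)$, $o(\cdot)$, $\asymp$ are uniform in $n$ and in the parameters introduced below. Limits refer to $n\to\infty$.
\item We write $\delta^*Y=\frac12\mathcal L_Yg$, $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $\beta(k)=\dv k-\frac12d\tr k$. The linearized Ricci tensor is $D\Rc$. On a Ricci-flat manifold, $D\Rc(h)-\delta^*\beta(h)=-\frac12\Delta_Lh$, where $\Delta_L=\Delta+\mathcal Rm\,*$ is the Lichnerowicz Laplacian.
\item On $\R^3$, with points $y$ and Euclidean metric $\gamma_0$, we use cylindrical coordinates $(\rho,l,z)$, where $l$ is the angle. The unit circle $\{\rho=1,z=0\}$ is $\CC$, with points $p(l)$ and length measure $\delta_\CC$. We define $r,\theta$ by $\rho=1+r\cos\theta$, $z=r\sin\theta$.
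\item The cut-off function $\varphi=\varphi(r)$ equals $1$ for $r\le\frac14$ and $0$ for $r\ge\frac12$.
\item Estimates for explicitly given tensors may be differentiated. Each derivative costs one inverse power of the local scale.
\end{enumerate}

\section{Preliminaries}
\subsection{Circle invariant metrics}
\subsubsection{\textbf{Equations on the quotient}}
Consider a triple $(V,\gamma,\FF)$ on an oriented $3$-manifold, consisting of a positive function, a metric and a closed $2$-form. Put $B=*_\gamma\FF$. On a circle bundle with generator $K$ and connection $\Theta$, where $d\Theta=\FF$, define
$$g=V\gamma+V^{-1}\Theta^2.$$
The standard Kaluza-Klein formulas read
\begin{gather}
2V^2\Rc(K,K)=\Delta\log V+V^{-2}|B|^2,\qquad 2\Rc(K,\cdot)|_H=\curl(V^{-2}B),\label{eq:KK1}\\
\Rc|_H+V^2\Rc(K,K)\gamma=\Rc_\gamma-\tfrac12V^{-2}(dV\otimes dV-B\otimes B).\label{eq:KK2}
\end{gather}
Here $H$ is the horizontal distribution, and the right-hand sides refer to $\gamma$. On invariant functions $\Delta_g=V^{-1}\Delta_\gamma$. \emph{All four dimensional integrals will be divided by the period of $K$}, so that the volume element is $V\,dV_\gamma$.

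The metric $g$ is Ricci-flat if $\gamma$ is flat and $B=dV$. It is also Ricci-flat if, for a function $\sigma$ and a constant $\kappa>0$,
\begin{equation}\label{eq:Ehlers}
\Delta_\gamma\sigma=0,\qquad \Rc_\gamma=\tfrac12\kappa^2d\sigma\otimes d\sigma,\qquad V=\kappa^{-1}\sinh\kappa\sigma,\qquad B=d\sigma .
\end{equation}

\subsubsection{\textbf{Comparing operators}}\label{sec:compare}
We identify $K$-invariant tensors with their components in the coframe $V^{-1/2}\Theta$, $V^{1/2}dy^i$. These components are functions on the base. The structure functions of this coframe are $V^{-1/2}$ times linear expressions in $d\log V$ and $B/V$. Hence
\begin{equation}\label{eq:op}
(h,V^{1/2}Y)\longmapsto V\big(D\Rc(h)+\delta^*Y\big)
\end{equation}
is an operator on the base, whose coefficients are universal smooth functions of $\gamma$, $d\log V$, $B/V$ and their derivatives. We compare the operators of different triples in this form. No global bundle is needed for this, and the two functions $V$ need not be close.

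\subsection{The ring}\label{sec:ring}
\subsubsection{\textbf{The metric and its obstruction}}
Define
$$\sigma_0(y)=\frac12\int_0^{2\pi}\frac{dl}{|y-p(l)|},\qquad F_0(y)=\int_0^{2\pi}|y-p(l)|\,dl .$$
Then $\Delta\sigma_0=-2\pi\delta_\CC$ and $\Delta F_0=4\sigma_0$. As $r\to0$,
\begin{equation}\label{eq:nearring}
\sigma_0=\log(8/r)+O(r\log r),\qquad F_0=8+4r\cos\theta+O(r^2\log r).
\end{equation}
Let $\hat g$ be the Ricci-flat metric of the triple $(\sigma_0,\gamma_0,*d\sigma_0)$ over $\R^3\setminus\CC$. A $K$-invariant tensor is called \emph{axisymmetric} if it is invariant under the rotations in $l$ and the reflections $l\mapsto-l$ and $z\mapsto-z$. Reflections always act on $\Theta$ by a change of sign.

At infinity $\sigma_0=\pi|y|^{-1}+O(|y|^{-3})$. The potential $\pi|y|^{-1}$ gives the flat metric of $\R^4\setminus\{0\}$, in coordinates $x$ with $|x|^2=4\pi|y|$. The two connections differ by an axisymmetric form of size $O(|y|^{-3})$. So $\hat g$ is flat up to $O(|x|^{-4})$, and $F_0=\frac12|x|^2+O(|x|^{-2})$. Let $X_0$ be the Euler field $x\cdot\partial_x$, cut off so that it vanishes for $|y|\le10$.

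Since $\Delta_{\hat g}F_0=4$, the tensor
$$\oo=\nabla^2F_0-\hat g$$
is trace-free and divergence-free, and $\Delta_L\oo=0$. It is therefore $L^2$-orthogonal to $D\Rc(h)+\delta^*Y$ whenever $h,Y$ have compact support away from $\CC$. At infinity $\oo=O(|x|^{-4})$. With $e_0=\sigma_0^{1/2}K$, \eqref{eq:nearring} gives
\begin{equation}\label{eq:o}
|\oo|\le \frac{C}{r\sigma_0^2},\qquad \oo(e_0,e_0)=\frac{2\cos\theta}{r\sigma_0^{2}}+O(1)\qquad(r\le\tfrac12).
\end{equation}
Write $\delta^*X_0-\hat g=\oo+\delta^*(X_0-\nabla F_0)$ and integrate by parts. The boundary term at $\CC$ is $O(\sigma_0^{-2})$, and we find
\begin{equation}\label{eq:I}
\int\langle\delta^*X_0-\hat g,\oo\rangle=\int|\oo|^2=:I\in(0,\infty).
\end{equation}

\subsubsection{\textbf{The linearized equations}}
In this paragraph $V=\sigma_0$, and vector calculus refers to $\gamma_0$. Describe a variation $h$ of $\hat g$ by the variations $(v,a,b)$ of $(V,\Theta,\gamma)$. Its components in the coframe are of the size of $v/V$, $a/V$ and $b$. The variation of $V^{-2}(B-dV)$ is
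\begin{equation}\label{eq:e}
e=V^{-2}\big(\curl a-\nabla v+(b-\tfrac12\tr b)\nabla V\big).
\end{equation}
For a horizontal field $Y$ we have
$$\mathcal L_Y\hat g=(YV)\gamma_0+V\mathcal L_Y\gamma_0-V^{-2}(YV)\Theta^2+2V^{-1}\Theta\odot(\nabla V\times Y).$$
Put $\eta=VY$ and $\tilde e=e-Y$. Linearizing \eqref{eq:KK1} and \eqref{eq:KK2}, we see that $D\Rc(h)+\delta^*Y=k$ is equivalent to the following system on $\R^3\setminus\CC$:
\begin{equation}\label{eq:system}
\begin{aligned}
\dv\tilde e+V^{-1}\dv\eta&=k_1:=-2Vk(K,K),\\
\curl\tilde e+V^{-1}\curl\eta&=k_2:=2k(K,\cdot)|_H,\\
D\Rc_{\gamma_0}(b)+\delta^*\eta+dV\odot\tilde e&=k_3:=k|_H+V^2k(K,K)\gamma_0 .
\end{aligned}
\end{equation}
Taking $Y=0$ gives
\begin{equation}\label{eq:trace}
V\tr D\Rc(h)=\tr D\Rc_{\gamma_0}(b)+\dv(Ve).
\end{equation}
Moreover $S=D\Rc(h)$ satisfies $\beta(S)=0$. So on any compact domain away from $\CC$, with outer normal $\mathbf n$,
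\begin{equation}\label{eq:pair}
\int\langle S,\oo\rangle=\int\tr S+\oint\big(S-\tfrac12(\tr S)\hat g\big)(\nabla F_0,\mathbf n).
\end{equation}

Two variations will be important. The \emph{shift} $h_\sh$ has $(v,a,b)=(\varphi,0,0)$. The \emph{cone} $h_\cone$ has $(v,a,b)=(0,0,b_\cone)$, where $b_\cone=2\varphi\,(dr^2+dl^2)$. Put $k_\sh=D\Rc(h_\sh)$ and $k_\cone=D\Rc(h_\cone)$.

\begin{lemma}\label{lem:cone}
The tensor $k_\sh$ is supported in $\{\frac14\le r\le\frac12\}$, and $V|k_\cone|\le C/r$. Moreover
$$\int\tr k_\sh=\int\langle k_\sh,\oo\rangle=0,\qquad\int\tr k_\cone=-8\pi^2.$$
The pointwise part $\Sigma_\cone$ of $D\Rc_{\gamma_0}(b_\cone)$ is $O(1/r)$, and $\beta(\Sigma_\cone)=-2\pi\delta_\CC\,\partial_\rho$ as distributions on $\R^3$.
\end{lemma}
\begin{proof}
For $h_\sh$ we have $b=0$ and $e=-V^{-2}\nabla\varphi$. The claims follow from \eqref{eq:system}, \eqref{eq:trace} and \eqref{eq:pair}.

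The plane metric $(1+2t)dr^2+r^2d\theta^2$ is a flat cone with angle defect $2\pi t+O(t^2)$. Hence, as distributions,
$$D\Rc_{\gamma_0}(b_\cone)=\Sigma_\cone+2\pi\delta_\CC\,(dr^2+r^2d\theta^2),\qquad\Sigma_\cone=O(1/r).$$
The left side is annihilated by $\beta$, and its trace is a divergence. The curvature vector of $\CC$ is $-\partial_\rho$, so $\beta$ of the last term is $-2\pi\dv(\delta_\CC\,\partial_l\otimes\partial_l)=2\pi\delta_\CC\partial_\rho$. This gives the formula for $\beta(\Sigma_\cone)$, and also $\int_{\R^3}\tr\Sigma_\cone=-8\pi^2$. Finally $(b_\cone-\frac12\tr b_\cone)\partial_r=O(r)$, so $e=O(1/V)$ by \eqref{eq:nearring}. Now use \eqref{eq:system} and \eqref{eq:trace}.
\end{proof}

\subsection{The Taub-bolt metric}
The metric $g_\TB$ is the solution \eqref{eq:Ehlers} with
$$\kappa=1,\qquad\gamma=d\xi^2+(\xi^2-1)g_{\mathbb S^2},\qquad\sigma=\log\frac{2(\xi+1)}{\xi-1}\qquad(\xi>1),$$
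and with $K$ of period $8\pi$. It is completed smoothly by a $2$-sphere at $\xi=1$, the \emph{bolt}, which is the fixed set of $K$. The group $O(3)$ of the base lifts to isometries. If $\omega_1,\omega_2,\omega_3$ are the coordinate functions of $\mathbb S^2$, then the functions $x_i=\xi\omega_i$ are harmonic. The following fact is proved in the appendix.

\begin{proposition}\label{prop:TB}
Every $K$-invariant solution of $\Delta_Lk=0$ on $g_\TB$ with $|k|=O(\xi^{-1/2})$ is a linear combination of $\nabla^2x_1,\nabla^2x_2,\nabla^2x_3$.
\end{proposition}

\subsection{The periodic chain}
In this subsection $(r,\theta,l)$ are cylindrical coordinates of $\R^2\times\R$. For small $\kappa>0$ put $m=\kappa\ell/4$. The \emph{rods} are the segments $\{r=0,\ |l-j\ell|\le m\}$, $j\in\Z$. Let $\sigma_c$ be the $\ell$-periodic Newtonian potential of the rods, with linear density $1/\kappa$. Its additive constant is fixed by $\sigma_c-\log(8/r)\to c$ as $r\to\infty$. Define $\nu$ by
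\begin{equation}\label{eq:nu}
d\nu=\tfrac14\kappa^2r\big[((\partial_r\sigma_c)^2-(\partial_l\sigma_c)^2)\,dr+2\,\partial_r\sigma_c\,\partial_l\sigma_c\,dl\big],
\end{equation}
with $\nu=0$ on the axis between the rods. This is consistent, and $\nu$ is periodic, because $\sigma_c$ is even about $l=0$ and about $l=\ell/2$. By Weyl's classical description of static axisymmetric metrics, $\sigma_c$ and
$$\gamma_c=e^{2\nu}(dr^2+dl^2)+r^2d\theta^2$$
satisfy the first two equations of \eqref{eq:Ehlers}. For $|c|\le1$ we have $\sigma_c>0$ on $\{r\le1\}$, and we obtain a Ricci-flat metric there, the \emph{chain}. Its curvature form is the Euclidean Hodge dual of $d\sigma_c$, and has flux $\pm2\pi\ell$ around each rod.

\begin{lemma}\label{lem:chain}
Let $K$ have period $2\pi\ell$. For large $n$ and $|c|\le1$ there is $\kappa=\kappa(c)=\log2/(L+O(1))$, smooth in $c$, such that the chain is completed smoothly by one bolt over each rod. Let $\dd$ be $m$ plus the distance to the nearest center of a rod. Then:
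\begin{enumerate}
\item on $\{\dd\le\ell L^{-1/3}\}$, the chain is within $O(\kappa)$ of $m^2\kappa^{-1}g_\TB$ in scale invariant norms;
\item on $\{3m\le\dd\le2\ell\}$, we have $\kappa\sigma_c=\log2+O(\kappa+m/\dd)$ and $\nu=O(\kappa^2+m^2/\dd^2)$;
\item for $r\ge\ell$, up to errors $O(e^{-r/\ell})$, we have $\sigma_c=\log(8/r)+c$ and $\nu=\bar\nu(r):=\frac14\kappa^2\log(r/\ell)+\nu_0$, where $\nu_0=O(\kappa^2)$ is a constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Near the rod centered at the origin, use the coordinates $\xi\ge1$, $|\zeta|\le1$ given by $l=m\xi\zeta$ and $r^2=m^2(\xi^2-1)(1-\zeta^2)$. Write
$$\sigma_c=\kappa^{-1}\log\frac{\xi+1}{\xi-1}+H,\qquad\nu=\frac12\log\frac{\xi^2-1}{\xi^2-\zeta^2}+\hat\nu,$$
where the first terms are those of a single rod. Averaging the periodic Green's function over the rod shows that
$$H=c+\log(1/\ell)+\tilde H(r/\ell,l/\ell,\kappa).$$
Here $\tilde H$ does not depend on $n$. It is smooth in $(r/\ell)^2$, $l/\ell$ and $\kappa$, up to $\kappa=0$, on the region $|l|\le\frac34\ell$, and it is even in $l$. We define $\kappa(c)$ by
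\begin{equation}\label{eq:kappa}
\kappa H(0,m)=\log2 .
\end{equation}
This is solvable as claimed, since $\log2/\kappa-\tilde H(0,\kappa/4,\kappa)$ has negative derivative for small $\kappa$.

The following computation is that for a distorted black hole~\cite{GeH}. We have
$$\gamma_c=m^2e^{2\hat\nu}\Big(d\xi^2+\frac{\xi^2-1}{1-\zeta^2}\,d\zeta^2\Big)+m^2(\xi^2-1)(1-\zeta^2)\,d\theta^2,$$
and \eqref{eq:nu} becomes
$$d\hat\nu=-\kappa m\Big[H_l\,d\zeta+m(1-\zeta^2)\frac{H_r}{r}\,d\xi\Big]+\frac{\kappa^2r}4\big[(H_r^2-H_l^2)dr+2H_rH_l\,dl\big].$$
Thus $\hat\nu$ is smooth in $(\xi,\zeta)$ up to the boundary, is $O(\kappa^2)$, and vanishes at $\zeta=\pm1$. On $\xi=1$ we get $d\hat\nu=-\kappa\,dH$, so $\hat\nu+\kappa H=\log2$ there by \eqref{eq:kappa}. Next,
$$V=\frac1{2\kappa}\Big(e^{\kappa H}\frac{\xi+1}{\xi-1}-e^{-\kappa H}\frac{\xi-1}{\xi+1}\Big).$$
The connection is $(m/\kappa)\Theta_\TB$ plus a smooth multiple of $r^2d\theta$, with coefficient $O(1/\ell)$. All terms of the metric are therefore smooth on the Taub-bolt manifold, provided that $Vm^2e^{2\hat\nu}d\xi^2+V^{-1}\Theta^2$ has no cone angle at $\xi=1$. This requires the period to be $4\pi m\kappa^{-1}e^{\hat\nu+\kappa H}=2\pi\ell$, which is our choice.

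Since $\kappa H=\log2+O(\kappa)$, the same formulas give (1) and (2). For (3), expand $\sigma_c$ in a Fourier series in $l$, and integrate \eqref{eq:nu} along the plane $l=\ell/2$.
\end{proof}

\section{The approximate solitons}
\subsection{The manifold and its symmetries}
From now on $(r,\theta,l)$ are again the coordinates around $\CC$, so that the rods are $n$ arcs of $\CC$. Let $\Omega$ be their complement in $\R^3$. We use two parameters,
\begin{equation}\label{eq:params}
|c|\le\tau^{2/3},\qquad|\lambda/\lambda_*-1|\le\varepsilon_0,\qquad\text{where }\lambda_*=8\pi^2\tau/I .
\end{equation}
The small constant $\varepsilon_0$ will be fixed in Proposition~\ref{prop:key}.

We define a triple on $\Omega$. On $\{r\le\ell^{1/2}\}$ it is the chain. On $\{r\ge2\ell^{1/2}\}$ it is
\begin{equation}\label{eq:outer}
\begin{gathered}
V=(1-\varphi)\sigma_0+\varphi\,\kappa^{-1}\sinh\kappa(\sigma_0+c),\qquad\FF=*_{\gamma_0}d\sigma_0,\\
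\gamma=\gamma_0+(e^{2\varphi\bar\nu}-1)(dr^2+dl^2).
\end{gathered}
\end{equation}
By \eqref{eq:nearring} and Lemma~\ref{lem:chain}, the two triples differ by $O(\ell^{1/2}L)$ where $r\asymp\ell^{1/2}$. The two curvature forms have the same flux through the tori $r=\mathrm{const}$. Their difference is $d(a_1dl+a_2d\theta)$, where $a_1=O(r\log r)$ and $a_2$ is exponentially small. We interpolate $V$, $\gamma$ and this primitive with a cut-off function of $r$.

The space $\Omega$ is simply connected, and $\FF$ has flux $\pm2\pi\ell$ around each rod. So there is a unique circle bundle with period $2\pi\ell$ and a connection of curvature $\FF$. Adding the bolts gives a smooth complete manifold $(\tilde M,g)$. It has one end, diffeomorphic to that of $\R^4/\Z_n$, and $g=\hat g$ for $r\ge\frac12$.

Let $D$ be the finite group generated by $l\mapsto l+\ell$, $l\mapsto-l$ and $z\mapsto-z$. It preserves $V$ and $\gamma$. It preserves $\FF$ up to sign, the sign being that of the orientation. By uniqueness of the connection, its elements lift to bundle maps taking $\Theta$ to $\pm\Theta$. All such lifts form a compact group $G$ of isometries of $g$, which contains the circle action and preserves $X_0$. From now on all tensors on $\tilde M$ are $G$-invariant.

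\begin{lemma}\label{lem:top}
The manifold $\tilde M$ is simply connected, and $G$ contains a subgroup $\Z_n$ which acts freely and preserves the orientation. The quotient $M_n$ has $\chi(M_n)=2$.
\end{lemma}
\begin{proof}
The fundamental group of the bundle is generated by the fiber, which bounds a disc at a bolt. The fixed set of the circle action consists of $n$ two-spheres, so $\chi(\tilde M)=2n$.

A lift of the rotation $l\mapsto l+\ell$ commutes with parallel transport. It therefore turns all fibers over the axis $\rho=0$ by the same angle. Choose the lift for which this is $1/n$ of a full turn. Its $n$-th power covers the identity, preserves $\Theta$ and is trivial over the axis, so it is the identity. The lower powers have no fixed point over the axis. They have none elsewhere, since they move every other point of $\R^3$.
\end{proof}

Over the range \eqref{eq:params}, the length $m$ varies by a factor $1+o(1)$. Rescale the base near each center by this factor, and cut off the rescaling at scale $\ell/10$. This identifies the spaces $\Omega$ for different $c$, preserving $(\xi,\zeta,\theta)$ near the rods. The curvature forms then differ by differentials of $G$-invariant $1$-forms supported in $\{r\le2\ell^{1/2}\}$ and smooth at the bolts. So we may regard $\tilde M$ and $G$ as independent of $c$. The metrics $g$ depend smoothly on $c$, and differ from one another by $o(1)$ in scale invariant norms.

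\subsection{Weighted norms and the error}
Let $\dd$ be a smooth invariant function comparable to $m$ plus the distance in $\R^3$ to the nearest center. Thus $\dd\asymp r$ for $r\ge\ell$. The metric $g$ has uniformly bounded geometry on local covers at the scale
$$\sca=\dd\,\min\{\sigma_0,L\}^{1/2}.$$
Away from the bolts $\sca^2\asymp V\dd^2$, and at infinity $\sca\asymp|x|$. Define the weight
$$w=\begin{cases}\ell^{5/4}\dd^{-1/2},&\dd\le\ell,\\ \dd^{3/4},&\ell\le\dd\le1,\\ \dd^{-1/2},&1\le\dd\le L,\\ L^{-1/2},&\dd\ge L.\end{cases}$$
Note that $w\le C$. Let $|u|_j$ be the supremum of $w^{-1}$ times the scale invariant $C^{j,1/2}$-norm of $u$ at scale $\sca$. Put $\mathcal Dh=\frac12\mathcal L_{X_0}h-h$. We measure sources $k$ and unknowns $(h,Y)$ by
$$\|k\|=|\sca^2k|_0,\qquad\|(h,Y)\|=|h|_2+|\sca Y|_1+\tau\|\mathcal Dh\| .$$

We want to solve
\begin{equation}\label{eq:E}
\mathcal E(h,Y):=\Rc_{g+h}+\tfrac12\mathcal L_{\lambda X_0+Y}(g+h)-\lambda(g+h)=0 .
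\end{equation}
Expand
$$\mathcal E(h,Y)=\mathcal E(0,0)+D\Rc(h)+\delta^*Y+\lambda\mathcal Dh+Q(h,Y).$$
The remainder $Q$ consists of $\frac12\mathcal L_Yh$ and the nonlinear part of the Ricci tensor. Since $w\le C$, all small $u=(h,Y)$ and $u'=(h',Y')$ satisfy
\begin{equation}\label{eq:Q}
\|Q(u)-Q(u')\|\le C(\|u\|+\|u'\|)\|u-u'\|,\qquad|Q(u)|\le C\|u\|^2w^2\sca^{-2}.
\end{equation}

\begin{lemma}\label{lem:error}
We have $\|\Rc_g-c\,k_\sh\|\le C\tau$ and $\|\mathcal E(0,0)-c\,k_\sh\|\le C\tau$. Moreover
\begin{equation}\label{eq:total}
\int_{\tilde M}\Sc_g=-8\pi^2\tau+o(\tau).
\end{equation}
\end{lemma}
\begin{proof}
The metric is Ricci-flat for $r\le\ell^{1/2}$ and for $r\ge\frac12$. In the interpolation region $\sca^2|\Rc_g|\le C\ell^{1/2}L=o(\tau w)$.

Suppose $2\ell^{1/2}\le r\le\frac14$, and write $\sigma=\sigma_0+c$. Here $\bar\nu=O(\tau)$, $\kappa^2\sigma=O(\tau)$ and $V\asymp\sigma$. The Hodge stars of $\gamma$ and $\gamma_0$ differ by $O(\tau r)$ on $dr$, and by $O(\tau)$ in general. With \eqref{eq:nearring}, this gives $B-d\sigma=O(\tau\sigma)$. Since $\dv_\gamma B=0$, also $\Delta_\gamma\sigma=O(\tau\sigma/r)$.

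If $\rho$ were replaced by $1$ in $\gamma$, its Ricci tensor would be exactly $\frac12\kappa^2r^{-2}dr^2$. If $\bar\nu$ were replaced by $0$, it would be flat. Hence
$$\Rc_\gamma=\tfrac12\kappa^2r^{-2}dr^2+O(\tau/r)=\tfrac12\kappa^2d\sigma\otimes d\sigma+O(\tau/r).$$
Inserting these three estimates in \eqref{eq:KK1} and \eqref{eq:KK2} gives
\begin{equation}\label{eq:Rcneck}
V|\Rc_g|\le C\tau/r .
\end{equation}
Thus $\sca^2|\Rc_g|\le C\tau w$ in this region.

On compact sets away from $\CC$ we have $\bar\nu=\tau+O(\kappa^2)$, $\kappa^2=o(\tau)$ and $c^2=o(\tau)$. Therefore
\begin{equation}\label{eq:expansion}
g=\hat g+c\,h_\sh+\tau h_\cone+o(\tau),\qquad\Rc_g=c\,k_\sh+\tau k_\cone+o(\tau).
\end{equation}
This proves the first estimate. The second follows because $\delta^*X_0-g=O((1+\dd)^{-2})$. Finally, \eqref{eq:total} follows from \eqref{eq:Rcneck}, \eqref{eq:expansion}, Lemma~\ref{lem:cone} and dominated convergence.
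\end{proof}

\subsection{A harmonic coordinate}
Let $\xx$ be the $K$-invariant, periodic harmonic function on the part $\{r\le1\}$ of the chain which equals $\cos\theta$ at $r=1$. We also regard it as a function on the part $\{r\le\frac14\}$ of $\tilde M$.

\begin{lemma}\label{lem:x}
We have $|\xx|\le C(r+\ell)^{7/8}$, and $\xx\to r\cos\theta$ smoothly on compact subsets of $\{0<r<1\}$. Near each bolt, a positive multiple of $\xx$ converges smoothly to $x_1$ on compact subsets of the Taub-bolt manifold, where $\omega_1$ is the direction $\theta=0$.
\end{lemma}
\begin{proof}
By symmetry and the maximum principle, $\xx=\phi(r,l)\cos\theta$ with $\phi>0$ for $r>0$, and $A(r)=\max_l\phi(r,l)$ is non-decreasing. The equation is
$$\phi_{rr}+r^{-1}\phi_r+\phi_{ll}=e^{2\nu}r^{-2}\phi .$$
For $r\ge\ell$ we have $\nu=o(1)$, so $r^{\pm7/8}$ are supersolutions. Hence
$$A(r)\le r^{7/8}+A(\ell)(\ell/r)^{7/8}.$$
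Taking $r=2\ell$ and using $A(\ell)\le A(2\ell)$ gives $A(\ell)\le C\ell^{7/8}$. This proves the bound. Any limit of $\phi$ is a bounded solution of $\phi_{rr}+\phi_r/r=\phi/r^2$ with $\phi(1)=1$, so it equals $r$.

Near a bolt, normalize $\xx$ at a fixed point of $\{\omega_1>0\}$. By the Harnack inequality up to the boundary, a subsequence converges to a harmonic function which is odd in $\omega_1$ and positive on $\{\omega_1>0\}$. Expand it in spherical harmonics. A coefficient of degree $j$ is a multiple of the Legendre polynomial $P_j(\xi)$. By positivity, it is bounded by a multiple of the coefficient of $\omega_1$, which is linear in $\xi$. So the limit is a positive multiple of $x_1$.
\end{proof}

Fix a non-negative cut-off function of $\xi$ which equals $1$ for $\xi\le2$ and $0$ for $\xi\ge3$. Let $k_{\rm b}$ be the product of this function with $\nabla^2\xx$ near each bolt, multiplied by a positive constant so that $\|k_{\rm b}\|=1$. It is trace-free and $G$-invariant.

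\section{The linearized equation}
We first invert the linearized operator on each model. On a model, the norms are defined by the same formulas as above, with the relevant part of $w$ extended to the whole model.

\subsection{The bolt and the lattice}
\begin{lemma}\label{lem:L1}
On $g_\TB$ use the weight $w=\xi^{-1/2}$. Consider $K$-invariant tensors that are also invariant under the reflections in $\omega_2$ and $\omega_3$. Let $k_\TB$ be the above cut-off of $\nabla^2x_1$. Then $(h,Y,\mu)\mapsto D\Rc(h)+\delta^*Y-\mu k_\TB$ has a bounded right inverse.
\end{lemma}
\begin{proof}
Take $Y=-\beta(h)$. On $K$-invariant tensors, $V\Delta_L$ is asymptotic to the Laplacian of $\R^3$. By~\cite{LM}, $\Delta_L$ is Fredholm for the weight $\xi^{-1/2}$, and its range is the annihilator of its kernel. By Proposition~\ref{prop:TB}, the invariant part of the kernel is spanned by $\nabla^2x_1$. This tensor is real analytic and non-zero, so it pairs positively with $k_\TB$.
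\end{proof}

\begin{lemma}\label{lem:L2}
On the flat base $\R^2\times\R/\ell\Z$, with $V$ constant and $\FF=0$, let $\dd$ be the distance to the origin. Use the first two lines in the definition of $w$. Then \eqref{eq:op} has a right inverse, bounded independently of $\ell$. The same holds on $\R^2$ with the weight $r^{3/4}$.
\end{lemma}
\begin{proof}
With $Y=-\beta(h)$, the operator is $-\frac12\Delta$ on components. Scale to $\ell=1$, and let $\Gamma$ be the Green's function. It is $O(1/\dd)$ near the origin and $\frac1{2\pi}\log r+O(e^{-r})$ at infinity. Integrate the source against the kernel
$$\Gamma(y-y')-\tfrac1{2\pi}\log(1+r(y')).$$
For $r(y')\ge2(1+r(y))$ this kernel is $O((1+r(y))/r(y'))$. It follows that sources of size $w\dd^{-2}$ produce solutions of size $w$. Schauder estimates give the rest. On $\R^2$, use the kernel $\frac1{2\pi}\log(|y-y'|/|y'|)$.
\end{proof}

\subsection{The ring}
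On $\hat g$ we use the weight $r^{3/4}$ near $\CC$ and $|y|^{-1/2}$ at infinity.

\begin{lemma}\label{lem:L3}
On axisymmetric tensors, $(h,Y,\mu)\mapsto D\Rc(h)+\delta^*Y-\mu k_\sh$ has a bounded right inverse.
\end{lemma}
\begin{proof}
\emph{Step 1: reduction near the ring.} On $\{r\le r_*\}$, the operator \eqref{eq:op} is within $O(1/|\log r_*|)$ of the flat operator on $\R^2$. For small $r_*$, Lemma~\ref{lem:L2} and a Neumann series solve the equation exactly near $\CC$. Cutting off this solution, we reduce, in a bounded linear way, to sources $k$ that vanish on a fixed neighborhood of $\CC$.

\emph{Step 2: solving up to a cone.} For such $k$ we solve \eqref{eq:system}, with $V=\sigma_0$. Call an axially invariant vector field \emph{meridional} if it is orthogonal to $\partial_l$, and \emph{azimuthal} if it is parallel to $\partial_l$. Azimuthal fields are divergence-free. By symmetry $k_2$ is azimuthal, and
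$$J=V^{-1}\big(2\beta(k_3)-k_1\nabla V+\nabla V\times k_2\big)$$
is meridional. By Helmholtz decomposition on $\R^3$, we find successively a function $u$, an azimuthal field $q$, and meridional fields $\eta,\tilde e$, all decaying at infinity, such that
\begin{gather*}
\nabla u-\curl q=J,\qquad\dv\eta=Vu,\qquad\curl\eta=Vq,\\
\dv\tilde e=k_1-u,\qquad\curl\tilde e=k_2-q .
\end{gather*}
The first two equations of \eqref{eq:system} then hold. Near $\CC$ the fields $u,q,\tilde e$ are smooth, and $\eta$ is H\"older continuous with every exponent less than $1$.

Put $\Sigma=k_3-\delta^*\eta-dV\odot\tilde e$, which is $O(1/r)$ near $\CC$. As distributions on $\R^3$,
\begin{align*}
2\beta(\delta^*\eta)&=\Delta\eta=V(\nabla u-\curl q)+u\nabla V-\nabla V\times q,\\
2\beta(dV\odot\tilde e)&=\tilde e\,\Delta V+(\dv\tilde e)\nabla V-\nabla V\times\curl\tilde e .
\end{align*}
By the choice of $J$, we get $2\beta(\Sigma)=-\tilde e\,\Delta V=2\pi\tilde e\,\delta_\CC$. Symmetry forces $\tilde e=-2t\,\partial_\rho$ on $\CC$, for some $t\in\R$. Lemma~\ref{lem:cone} then gives $\beta(\Sigma-t\Sigma_\cone)=0$. Therefore $b'=-2\Delta^{-1}(\Sigma-t\Sigma_\cone)$ satisfies $\beta(b')=0$ and
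$$D\Rc_{\gamma_0}(b')=\Sigma-t\Sigma_\cone .$$

By potential estimates, $b'$ is H\"older continuous at $\CC$ with every exponent less than $1$. Its value on $\CC$ is a constant diagonal matrix in the frame $(\partial_\rho,\partial_l,\partial_z)$. We subtract $\mathcal L_Z\gamma_0$, where
$$Z=\varphi\big((c_1(\rho-1)+c_2)\partial_\rho+c_3z\partial_z\big),$$
to make this value zero. This does not change $D\Rc_{\gamma_0}(b')$. Now $b=b'+t\,b_\cone$ solves the third equation of \eqref{eq:system} away from $\CC$.

It remains to recover $v$ and $a$ from \eqref{eq:e}:
$$\curl a-\nabla v=V^2\tilde e+V\eta-(b-\tfrac12\tr b)\nabla V.$$
The right side is meridional, and is $O(r^{-\epsilon})$ near $\CC$ for every $\epsilon>0$. One more Helmholtz decomposition gives $v$ and an azimuthal $a$, both H\"older continuous with every exponent less than $1$. The form $a$ is odd in $z$, so it vanishes on $\CC$. The function $v$ has a constant value $\mu$ on $\CC$.

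At infinity, the same integrals give
\begin{gather*}
k_1,k_2,u,q,\eta,v,a=O(|y|^{-3/2}),\qquad k_3,J,\Sigma=O(|y|^{-5/2}),\\
\tilde e,\ b=O(|y|^{-1/2}).
\end{gather*}
The required H\"older bounds follow from Schauder estimates at each stage; in the first stage $J$ is in divergence form. We have obtained
\begin{equation}\label{eq:decomp}
k=D\Rc(h')+\delta^*Y+\mu k_\sh+t\,k_\cone,
\end{equation}
with $Y=\eta/V$, and with $(h',Y,\mu,t)$ bounded and linear in $k$.

\emph{Step 3: the value of $t$.} We claim that, for $k$ as in Step~2,
\begin{equation}\label{eq:t}
\int\langle k,\oo\rangle=-8\pi^2t .
\end{equation}
Let $h=h'+\mu h_\sh+th_\cone$, and cut off $h$ and $Y$ at infinity. By the decay of $\oo$, this does not change the pairing. Apply \eqref{eq:pair} on $\{r\ge\epsilon\}$. The area element of the boundary is comparable to $V^{1/2}r\,d\theta\,dl$, and $|\nabla F_0|+|Y|\le CV^{-1/2}$ there. Near $\CC$ we have $D\Rc(h)=-\delta^*Y=O(1/(rV^2))$. So the boundary term of \eqref{eq:pair} tends to zero with $\epsilon$. By \eqref{eq:o}, so does $\int\langle\delta^*Y,\oo\rangle=\oint\oo(Y,\mathbf n)$. Finally, $\int\tr D\Rc(h')$ is a flux of size $O(\epsilon^{3/4})$. Lemma~\ref{lem:cone} now gives \eqref{eq:t}.

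\emph{Step 4: removing the cone.} By Steps~1 and~2, every source has a decomposition \eqref{eq:decomp} with $|t|\le C\|k\|$. Suppose that $k_\cone$ were not in the range of our operator. Then $t$ would be uniquely determined by $k$. By \eqref{eq:t}, we would have $|\int\langle k,\oo\rangle|\le C\|k\|$ for all $k$ that vanish near $\CC$, with $C$ independent of the neighborhood.

Take for $k$ a bump of norm $1$ supported where $r\asymp\epsilon$, whose only non-zero component is $k(e_0,e_0)$, proportional to $\cos\theta$. By \eqref{eq:o}, the pairing is comparable to $\epsilon^{-1/4}|\log\epsilon|^{-2}$, which is unbounded. This is a contradiction. So $k_\cone$ lies in the range, and we substitute a fixed preimage in \eqref{eq:decomp}.
\end{proof}

Invariant tensors on $\tilde M$ need not be axisymmetric, but their remaining part oscillates rapidly.

\begin{lemma}\label{lem:L3b}
Consider $D$-invariant tensors on $\hat g$ whose average over rotations in $l$ vanishes. Let $\Omega'$ be an axisymmetric domain containing $\{\ell^{2/3}\le\dd\le L^{2/3}\}$ and of comparable size, with uniformly smooth boundary at scale $\dd$. Then the Dirichlet problem for $\Delta_L$ over $\Omega'$ has a uniformly bounded inverse.
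\end{lemma}
\begin{proof}
Such a tensor $h$ has period $\ell$ in $l$ and mean zero. Hence
$$|h|\le C\ell(1+\rho/\dd)\,w\,|h|_2\le C\ell^{1/3}w\,|h|_2 .$$
For large $n$, the zeroth order term in the Schauder estimate can be absorbed, and we get $|h|_2\le C\|\Delta_Lh\|$. The problem is self-adjoint and commutes with averaging, so injectivity implies surjectivity.
\end{proof}

\subsection{The Gaussian soliton}
\begin{lemma}\label{lem:L4}
On flat $\R^4\setminus\{0\}$, with $X_0=x\cdot\partial_x$, use the scale $|x|$ and the weight $\max\{|x|^{-1},\lambda^{1/2}\}$. Then $(h,Y)\mapsto D\Rc(h)+\delta^*Y+\lambda\mathcal Dh$ has an $O(4)$-equivariant right inverse, bounded independently of $\lambda$. The bound includes the term $\lambda\|\mathcal Dh\|$.
\end{lemma}
\begin{proof}
Scale to $\lambda=1$. With $Y=-\beta(h)$, the operator is $-\frac12(\Delta-x\cdot\nabla)$ on components. On the ball of radius $\frac12$, the function $|x|^{-1}$ is a barrier. Solving a Dirichlet problem there and cutting off, we reduce to sources $k$ that vanish near the origin.

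Let $\psi\ge0$ be a radial bump function and $A$ a symmetric matrix. The Gaussian mean of $\delta^*(\psi Ax)$ is a fixed positive multiple of $A$. So, by changing $Y$, we may assume that $k$ has Gaussian mean zero.

Let $P_tk(x)$ be the Gaussian average of $k(e^{-t}x+\sqrt{1-e^{-2t}}\,\cdot\,)$, and put $h=2\int_0^\infty P_tk\,dt$. Since $|k|\le C(1+|x|)^{-2}$, we have
$$|P_tk(x)|\le C(1+e^{-t}|x|)^{-2}.$$
Since the mean vanishes, also $|P_tk(x)|\le Ce^{-t}(1+|x|)$ for $t\ge1+\log(1+|x|)$. Hence $h$ is a bounded solution.

For derivative bounds at infinity, note that $h(x/\sqrt{-2t})$ solves a heat equation on $\{1\le|x|\le4\}\times[-1,0)$. Its source is bounded in $C^{1/2}$ in the space variables, uniformly in $t$. Brandt's interior estimate~\cite{Br} then bounds the solution in $C^{2,1/2}$ in the space variables on a smaller cylinder, uniformly up to $t=0$. This is the bound on $|h|_2$. The bound on $\mathcal Dh=\frac12x\cdot\nabla h$ follows from the equation.
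\end{proof}

\subsection{The key estimate}
On $\tilde M$ define
$$\mathcal P(h,Y,\mu_1,\mu_2)=D\Rc_g(h)+\delta^*Y+\lambda\mathcal Dh-\mu_1k_\sh-\mu_2k_{\rm b}.$$

\begin{proposition}[Key estimate]\label{prop:key}
There are $\varepsilon_0,C>0$ such that, for large $n$ and $(c,\lambda)$ as in \eqref{eq:params}, the operator $\mathcal P$ has a right inverse of norm at most $C$, depending continuously on $(c,\lambda)$.
\end{proposition}
\begin{proof}
First let $(c,\lambda)=(0,\lambda_*)$. Cover $\tilde M$ by the regions
\begin{align*}
U_1&=\{\dd\le\ell L^{-1/3}\},&U_2&=\{\ell L^{-2/3}\le\dd\le\ell^{1/3}\},\\
U_3&=\{\ell^{2/3}\le\dd\le L^{2/3}\},&U_4&=\{\dd\ge L^{1/3}\}.
\end{align*}
On $U_j$, the operator $\mathcal P$ differs from that of the $j$-th model by $o(1)$ in operator norm. We check this region by region.
\begin{enumerate}
\item On $U_1$ the model is the rescaled Taub-bolt metric. Use Lemma~\ref{lem:chain}(1), and Lemma~\ref{lem:x} for $k_{\rm b}$.
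\item On $U_2$ the model is flat. By Lemma~\ref{lem:chain} and \eqref{eq:outer}, $\gamma$ is $o(1)$-close to $dr^2+r^2d\theta^2+dl^2$, and $\dd(|d\log V|+|B|/V)=O(\kappa+m/\dd)=o(1)$. Now apply \S\ref{sec:compare}.
\item On $U_3$ the model is $\hat g$. Here $\gamma-\gamma_0=o(1)$. Both $\kappa\coth\kappa\sigma$ and $\kappa/\sinh\kappa\sigma$ equal $1/\sigma+O(\kappa)$. So $d\log V$ and $B/V$ both equal $d\log\sigma_0+o(1/\dd)$, and \S\ref{sec:compare} applies again.
\item On $U_4$ the model is the Gaussian soliton. The metric is flat up to $O(\dd^{-2})$, the operator $\mathcal D$ is exactly that of the model, and $\lambda\asymp1/L$.
\end{enumerate}
On the first three regions, the term $\lambda\mathcal Dh$ has relative size $O(L^{-1/3})$.

Let $\mathcal S_j$ be the right inverses of the models. For $j=3$ we apply Lemma~\ref{lem:L3} to the axisymmetric part of the source, and Lemma~\ref{lem:L3b} with $Y=-\beta(h)$ to the rest. All $\mathcal S_j$ preserve the symmetries.

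Choose an invariant partition of unity $\phi_j$ with transitions at $\dd\asymp\ell L^{-1/2}$, $\ell^{1/2}$ and $L^{1/2}$. The overlaps of the $U_j$ have logarithmic length at least $\frac13\log L$. So there are invariant functions $\psi_j$, supported in $U_j$ and equal to $1$ on the support of $\phi_j$, whose scale invariant derivatives are $O(1/\log L)$. Put
$$\mathcal Sk=\sum_j\psi_j\mathcal S_j(\phi_jk),$$
where the multipliers $\mu_1,\mu_2$ are not cut off. Then $\mathcal S$ is uniformly bounded. The commutators with the $\psi_j$ are $o(1)$, so $\|\mathcal{PS}-\mathrm{Id}\|=o(1)$.

For general $(c,\lambda)$, the operator $\mathcal P$ changes continuously, by at most $C\varepsilon_0+o(1)$ in norm. We keep the same $\mathcal S$, choose $\varepsilon_0$ small, and take $\mathcal S(\mathcal{PS})^{-1}$.
\end{proof}

\section{Proof of the main theorems}
\subsection{Solving modulo the obstructions}
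Lemma~\ref{lem:error}, Proposition~\ref{prop:key}, estimate \eqref{eq:Q} and the contraction principle give the following. For large $n$ and each $(c,\lambda)$ as in \eqref{eq:params}, there is a solution of
\begin{equation}\label{eq:mod}
\mathcal E(h,Y)=\mu_1k_\sh+\mu_2k_{\rm b},\qquad\|(h,Y)\|+|\mu_1-c|+|\mu_2|\le C\tau,
\end{equation}
which depends continuously on $(c,\lambda)$. In particular
\begin{equation}\label{eq:sign1}
\pm\mu_1>0\quad\text{when }c=\pm\tau^{2/3}.
\end{equation}

\subsection{The balancing formula}
\begin{proposition}\label{prop:balance}
For large $n$, we have $\pm\mu_2>0$ when $\lambda=(1\pm\varepsilon_0)\lambda_*$.
\end{proposition}
\begin{proof}
Fix a small $r_1>0$ and a large $R$. In this proof the constants $C$ and the terms $O(\cdot)$ do not depend on $r_1,R$ once $n$ is large. The terms $o(\cdot)$ may depend on them.

\emph{The test tensor.} Let $F$ equal $8+4\xx$ for $r\le r_1$ and $F_0$ for $r\ge2r_1$, with a cut-off interpolation in between. Put
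$$k^*=\nabla^2F-g,$$
where derivatives refer to $g$. The function $\xx$ is $g$-harmonic for $r\le\ell^{1/2}$, and $\gamma-\gamma_c=O(r)$ for $\ell^{1/2}\le r\le\frac14$. By Lemma~\ref{lem:x}, interior estimates and \eqref{eq:nearring}, we have on $\{r\le2r_1\}$
\begin{equation}\label{eq:F}
\sca|\nabla F|+\sca^2|\nabla^2F|\le C(\dd+\ell)^{7/8},\qquad|\Delta F-4|\le C(\dd+\ell)^{-1/8}.
\end{equation}
On $\{r\ge2r_1\}$, the quantities $k^*-\oo$ and $\Delta F-4$ are bounded by a multiple of $\tau^{2/3}$, which may depend on $r_1$. They vanish for $r\ge\frac12$. Direct integration gives
\begin{equation}\label{eq:ints}
\int_{r\le2r_1}w\sca^{-2}(\dd+\ell)^{-1/8}\le Cr_1^{5/8},\qquad\int_{r\le1}w^2\sca^{-4}(\dd+\ell)^{7/8}\le C .
\end{equation}
Indeed, the region $r\ge\ell$ contributes at most multiples of $\int r^{-3/8}dr$ and $\int r^{-5/8}dr$. The $n$ balls $\{\dd\le\ell\}$ contribute $O(\ell^{5/8})$ and $O(\ell^{3/8}L^2)$.

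Let $\psi$ be a radial cut-off function which equals $1$ for $|y|\le R$ and $0$ for $|y|\ge2R$. We pair \eqref{eq:mod} with $\psi k^*$, and examine the terms one at a time. Moving $\psi$ inside the derivatives of $h$ and $Y$ costs $O(\tau/R)$, because $\oo=O(|y|^{-2})$.

\emph{The Ricci term.} The tensor $S=\Rc_{g+\psi h}$ has compact support. It satisfies $|S|\le C\tau w\sca^{-2}$, except on the support of $k_\sh$, where $|S|\le C\tau^{2/3}$. Apply the contracted Bianchi identity of $g+\psi h$ to $dF$, and then replace this metric by $g$. The resulting error is at most
$$C\int|S|\big(|\psi h||\nabla^2F|+|\nabla(\psi h)||\nabla F|\big),$$
which is $o(\tau)$ by \eqref{eq:F} and \eqref{eq:ints}. Thus
$$\int\langle S,\nabla^2F\rangle=\frac12\int(\tr S)\Delta F+o(\tau).$$
Next, $\tr S-\Sc_g$ is a divergence plus terms quadratic in $h$ and its derivatives, which contribute $o(\tau)$. Using \eqref{eq:total} and \eqref{eq:ints}, we get
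$$\int\langle S,k^*\rangle=\int\Sc_g+\frac12\int(\Delta F-4)\tr S+o(\tau)=-8\pi^2\tau+O(\tau r_1^{5/8})+o(\tau).$$

\emph{The vector field.} Since $\dv\nabla^2F=d\Delta F+\Rc_g(\nabla F)$, we have
$$\int\langle\delta^*(\psi Y),k^*\rangle=\int(\Delta F-4)\dv(\psi Y)-\int\Rc_g(\psi Y,\nabla F)=O(\tau r_1^{5/8})+o(\tau).$$
The terms $\frac12\mathcal L_Yh$ and $\lambda\mathcal Dh$ contribute $o(\tau)$, again by \eqref{eq:ints}.

\emph{The soliton term.} Where $X_0=0$ we have $\langle\delta^*X_0-g,k^*\rangle=4-\Delta F$, and the corresponding integrand for $\hat g$ vanishes. Hence \eqref{eq:I} gives
$$\lambda\int\psi\langle\delta^*X_0-g,k^*\rangle=\lambda I+O(\tau r_1^{5/8})+O(\tau/R)+o(\tau).$$

\emph{The right-hand side.} By Lemma~\ref{lem:cone}, $\mu_1\int\langle k_\sh,k^*\rangle=O(\tau^{4/3})$. Since $k_{\rm b}$ is trace-free,
$$\Pi:=\int\langle k_{\rm b},k^*\rangle=4\int\langle k_{\rm b},\nabla^2\xx\rangle>0 .$$

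Adding up, and recalling that $8\pi^2\tau=I\lambda_*$, we arrive at
$$\Pi\,\mu_2=I(\lambda-\lambda_*)+O(\tau r_1^{5/8})+O(\tau/R)+o(\tau).$$
For $\lambda=(1\pm\varepsilon_0)\lambda_*$, the first term on the right is $\pm8\pi^2\varepsilon_0\tau$. It dominates if we choose $r_1$ small, $R$ large, and then $n$ large.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:limit}]
By \eqref{eq:sign1}, Proposition~\ref{prop:balance} and the Poincar\'e-Miranda theorem, there are parameters for which $\mu_1=\mu_2=0$. Then \eqref{eq:E} holds. Put
$$\tilde g_n=2\lambda(g+h),\qquad Z_n=\frac{\lambda X_0+Y}{2\lambda},$$
so that $\Rc_{\tilde g_n}+\frac12\mathcal L_{Z_n}\tilde g_n=\frac12\tilde g_n$.

The Bianchi identity gives $\Delta Z_n+\Rc(Z_n)=0$ weakly. In harmonic coordinates the two equations form an elliptic system, so $\tilde g_n$ and $Z_n$ are smooth. The metric is complete, and its curvature decays quadratically. The bound on $\mathcal Dh$ says that $x\cdot\nabla h=O(|x|^{-2})$. So $h$ has a limit along rays, and the end is asymptotically conical. The field $Z_n$ has linear growth, and is therefore complete.

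By Naber's theorem~\cite[Theorem~1.2]{Na}, a complete shrinking soliton of bounded curvature admits a function $f_n$ with $\Rc+\nabla^2f_n=\frac12\tilde g_n$. We average $f_n$ over $G$ and normalize it as in \eqref{eq:shrinker}. Then the soliton descends to $M_n=\tilde M/\Z_n$; call the metric $g_n$. Lemma~\ref{lem:top} gives the topological assertions. Since $\chi(M_n)\ne0$ and $\tilde M$ has one end, $M_n$ is not a quotient of the cylinder.

It remains to describe the limit. Put $\hat x=\sqrt{2\lambda}\,x$. For every $\epsilon>0$, the following hold on $\{|\hat x|\ge\epsilon\}$. The metric $\tilde g_n$ converges to the flat metric, uniformly in the conical $C^{2,1/2}$-norm. The field $Z_n$ equals $\frac12\hat x\cdot\partial_{\hat x}+o(1)$.

The field $Z_n-\nabla f_n$ is Killing and $G$-invariant, and we claim that it vanishes for large $n$. Otherwise, normalize it on an annulus and pass to a limit. We obtain a non-zero Killing field of $\R^4$ which commutes with the Hopf action and is invariant under the lifts of two orthogonal reflections of $\R^3$. Such a field lies in $\mathfrak u(2)=\R K\oplus\mathfrak{su}(2)$. Each reflection reverses $K$, and fixes in $\mathfrak{su}(2)$ only the rotation about the normal of its mirror. So the field is zero, a contradiction.

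Recall that $\Sc\ge0$ by~\cite{Ch}. From $f_n=\Sc+|Z_n|^2$ we get $f_n\to|\hat x|^2/4$ locally uniformly away from the vertex, and $f_n\ge|\hat x|^2/8$ for $|\hat x|\ge1$.

The complement of $\{|\hat x|\ge\epsilon\}$ in $M_n$ has diameter at most $C\epsilon+o(1)$, because $V^{1/2}$ is integrable along paths leaving the rods. Its volume is at most $(C\epsilon^4+o(1))n^{-2}$, because $K$ has period $4\pi^2/n$ and we divide by $\Z_n$. Since $|\nabla\sqrt{f_n}|\le\frac12$, we have
$$0\le\Sc\le f_n\le C\epsilon^2+o(1)$$
on this complement. On $\{|\hat x|\ge\epsilon\}$ the scalar curvature tends to zero uniformly. Hence $\sup\Sc\to0$, and the minimum points of $f_n$ converge to the vertex.

The end of $M_n$ is that of $\R^4/\Gamma_n$, where $\Gamma_n\subset T^2$ has order $n^2$. It is generated by the subgroup of order $n$ of the Hopf circle and a lift of the rotation $l\mapsto l+\ell$. These groups become dense in $T^2$, which proves Theorem~\ref{thm:limit}. Finally, by dominated convergence,
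$$n^2\int_{M_n}e^{-f_n}\,dV_{g_n}\longrightarrow\int_{\R^4}e^{-|\hat x|^2/4}\,d\hat x=(4\pi)^2 .$$
This is the assertion about the entropy.
\end{proof}

\section{Discussion}
Theorem~\ref{thm:main} shows that the Euler characteristic does not control the entropy of a non-compact 4-d Ricci shrinker, even together with a scalar curvature bound. Our construction uses the growth of the fundamental group in an essential way. The universal cover of $M_n$ has Euler characteristic $2n$ and entropy $-\log n+o(1)$. The following version of Conjecture~\ref{conj} is therefore not addressed here.

\begin{question}
Is the entropy of a simply connected, non-compact 4-d Ricci shrinker bounded below in terms of its second Betti number?
\end{question}

Conjecture~6.2 of~\cite{Huang} predicts an upper bound for the scalar curvature in terms of the Euler characteristic. Our examples are consistent with it. They do show, however, that the route suggested in~\cite{Huang}, from such a bound to an entropy bound, needs a further topological hypothesis.

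\appendix
\section{Deformations of the Taub-bolt metric}
We prove Proposition~\ref{prop:TB}. Rigidity theorems for Hermitian gravitational instantons are known in greater generality~\cite{BGL,AA}. We give a direct proof of the statement we need, using the gauge of Regge-Wheeler~\cite{RW}.

Let $k$ be as in the proposition. Its trace and its divergence are harmonic and decay, so they vanish by the Bochner formula and the maximum principle. Thus $D\Rc(k)=0$. The kernel is finite dimensional and $SO(3)$-invariant, so we may assume that $k$ has a fixed spherical harmonic degree $j$. We write $(v,a,b)$ for the variations of $(V,\Theta,\gamma)$. We first show that $k$ is a Lie derivative.

\subsubsection*{\textbf{Degree zero}}
Up to radial reparametrization, the spherically symmetric solutions of \eqref{eq:KK1} and \eqref{eq:KK2} near $g_\TB$ are
$$\gamma=d\xi^2+((\xi-\xi_0)^2-m^2)g_{\mathbb S^2},\qquad V=A_1\phi-A_2\phi^{-1},\qquad\phi=\frac{\xi-\xi_0+m}{\xi-\xi_0-m}.$$
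Their flux is proportional to $m\sqrt{A_1A_2}$. This four-parameter family is the general solution of an ODE, so it yields all linearized solutions.

Remove the $d\xi^2$-component of $b$ by a radial field that vanishes at $\xi=1$; this field is $O(\xi^{1/2})$. Then four quantities are stationary:
\begin{enumerate}
\item $\xi_0+m$, because $v/V$ is bounded;
\item $mA_1$, because the cone angle at the bolt is fixed;
\item $m^2A_1A_2$, because the flux is fixed;
\item $A_1-A_2$, because $k$ decays.
\end{enumerate}
Since $A_1\ne A_2$, all four parameters are stationary.

\subsubsection*{\textbf{Positive degree}}
Put $N=1/V$. For a Ricci-flat metric, \eqref{eq:KK1} gives a twist potential $\omega$ with $d\omega=V^{-2}B$. The map $(N,\omega)$ is harmonic into the metric $N^{-2}(dN^2-d\omega^2)$, which has constant curvature, and $\Rc_\gamma$ is half its pull-back. For $g_\TB$, the image is the geodesic $(1/\sinh\sigma,-\coth\sigma)$.

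The tangential and normal parts of a variation $(\dot N,\dot\omega)$ are, up to sign,
$$s=-(\dot N\cosh\sigma+\dot\omega),\qquad p=\dot N+\dot\omega\cosh\sigma .$$
The Killing field $\partial_\omega$ shows that normal Jacobi fields along the geodesic satisfy $d^2p/d\sigma^2=p$. So the linearized equations are
\begin{equation}\label{eq:app}
\Delta p=|\nabla\sigma|^2p,\qquad\Delta s+\dot\Delta\sigma=0,\qquad D\Rc_\gamma(b)=d\sigma\odot ds,
\end{equation}
where $\dot\Delta$ is the variation of the Laplacian.

The twist form is $\pm*(K^\flat\wedge dK^\flat)$. It is smooth on the four-manifold and vanishes on the bolt. So $\dot\omega$ is a smooth invariant function which is constant on the bolt. As $j\ge1$, this constant is zero, and $\dot\omega=O(N)$. Similarly $\dot\omega\to0$ at infinity. Thus $p$ and $s$ are bounded and decay.

Let $\mathcal Y$ be a spherical harmonic of degree $j$. For $p=p(\xi)\mathcal Y$, the first equation of \eqref{eq:app} is
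\begin{equation}\label{eq:Leg}
\big((\xi^2-1)p'\big)'=\Big(j(j+1)+\frac4{\xi^2-1}\Big)p .
\end{equation}
Its exponents at $\xi=1$ are $\pm1$. A bounded decaying solution therefore vanishes at both ends, and is zero by the maximum principle. Hence $p=0$.

Next write $s=s(\xi)\mathcal Y$ and, with operators taken on $\mathbb S^2$,
\begin{multline*}
b=b_1\mathcal Y\,d\xi^2+2\,d\xi\odot(b_2\,d\mathcal Y+b_5*\!d\mathcal Y)\\
+(\xi^2-1)\big(b_3\mathcal Y g_{\mathbb S^2}+b_4\mathring\nabla^2\mathcal Y+b_6\,\delta^*(*d\mathcal Y)\big).
\end{multline*}
The terms $b_4$ and $b_6$ are absent for $j=1$. Since $k$ is smooth, the $b_i$ are smooth up to $\xi=1$, and $b_2,b_5$ vanish there. The Lie derivative along
$$Z=z_1\mathcal Y\partial_\xi+z_2\nabla\mathcal Y+z_3*\!\nabla\mathcal Y$$
changes $b_1,b_2,b_4,b_5$ by $2z_1'$, $z_1+(\xi^2-1)z_2'$, $2z_2$ and $(\xi^2-1)z_3'$, respectively. We use it to remove $b_2$ and $b_5$, together with $b_4$ if $j\ge2$, or $b_1$ if $j=1$. This can be done with $z_1=O(\xi-1)$ and $z_2,z_3$ bounded at the bolt, and with $z_1=O(\xi^{1/2})$ and $z_2,z_3=O(\xi^{-1/2})$ at infinity. After this change, $s$ is still bounded, and $s,b_3,b_6$ still decay.

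For $j\ge2$, the trace-free tangential part of the last equation in \eqref{eq:app} gives $b_1=0$. Its mixed part is the linearized Codazzi equation, which gives
$$b_3'=-\sigma's,\qquad(j-1)(j+2)\,b_6'=0 .$$
Now $\dot\Delta\sigma=\sigma'b_3'\mathcal Y=-(\sigma')^2s\mathcal Y$. So $s$ also satisfies \eqref{eq:Leg}, and vanishes. Then $b_3$ and $b_6$ are constant, and vanish by decay.

\subsubsection*{\textbf{Conclusion}}
In all degrees, the variations of $V$, $\gamma$ and $\FF$ are Lie derivatives along one vector field $Z$ on the base. The form $a-\iota_Z\FF$ is closed, hence exact, and it is absorbed by adding a vertical component. So $k=\mathcal L_{\tilde Z}g_\TB$ away from the bolt. The field $\tilde Z$ is $K$-invariant, bounded near the bolt, and $O(\xi^{1/2})$ at infinity.

Since $\beta(k)=0$, the field $\tilde Z$ is harmonic. Being bounded, it extends smoothly across the bolt, which has codimension two. At infinity its components satisfy $\Delta_{\R^3}\tilde Z=O(\xi^{-5/2})$, so they converge to constants. Subtract a combination of the harmonic fields $\nabla x_1,\nabla x_2,\nabla x_3,K$ with the same limit. The difference is harmonic and decays, so it vanishes. As $K$ is Killing, $k$ is a combination of the $\nabla^2x_i$. \qed

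\end{document}
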